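\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\M}{\mathsf M}
\newcommand{\Sg}{\mathsf S}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Wb}{\overline{\mathcal W}}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\begin{center}
{\Large\bf On the localization of Yangian representations\\[1mm]
and moduli spaces of singular monopoles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

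\begin{abstract}
\noindent
The difference operator representations of the shifted Yangians of a simple Lie algebra $\g$ quantize the moduli spaces of singular monopoles. A Beilinson--Bernstein theorem for these quantizations is proved, for every $\g$ and every magnetic charge, with the open charts supplied by the coproduct. Under an explicit condition on the positions of the singularities, each coproduct is a flat ring epimorphism, and together they are faithfully flat. Thus the category of all modules is glued from categories of modules over tensor products. For dominant shifts in type $A$ the charts can be taken to be Weyl algebras. This covers the finite $W$-algebras of $\mathfrak{gl}(n)$ at sufficiently regular central characters.
\end{abstract}

\section{Introduction}

Gerasimov, Kharchev, Lebedev and Oblezin \cite{GKLO} found that the Yangian of any simple Lie algebra $\g$ acts by difference operators in finitely many variables, and they recognized a moduli space of monopoles in the classical limit. Their formulas were later extended to the shifted Yangians $Y_\mu$ \cite{KWWY}, \cite{BFN2}, \cite{NW}. The image is the truncated shifted Yangian $Y_m(r)$, which depends on a magnetic charge $m$ and on the positions $r$ of finitely many singularities. It quantizes a generalized slice $\Wb^\lambda_\mu$ in the affine Grassmannian, the algebraic model of a moduli space of singular monopoles. In type $A$ this family contains the central quotients of $U(\mathfrak{gl}(n))$ and of all its finite $W$-algebras \cite{BK}, \cite{WWY}. Highest weight modules over $Y_m(r)$ have been studied in depth \cite{KTWWY}, \cite{HZ}, \cite{KLLPW}. Much less is known about arbitrary modules.

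In this paper we show that arbitrary modules can be described locally, and that the Yangian itself provides the charts. Divide the singularities into two groups $r'$ and $r''$. Every way of distributing the charge between the groups gives a coproduct
$$Y_m(r)\longrightarrow Y_{m-n}(r')\otimes Y_n(r'').$$
Under an ordering condition on $r'$ and $r''$ that does not involve $m$, these maps are flat epimorphisms and form a faithfully flat family (Theorem \ref{main}). For finitely generated commutative algebras these properties characterize a Zariski open covering. It follows that the tensor product of arbitrary modules is a fully faithful functor for all but finitely many values of the spectral parameter. It also follows that every simple module is the socle of a simple module over a chart. Repeating the construction leads to charts whose factors have one singularity each. For simply-laced $\g$, dominant $\mu$ and minuscule singularities we obtain a covering by Weyl algebras (Theorem \ref{weyl}).

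The model for these statements is the Beilinson--Bernstein theorem \cite{BB} in its ring-theoretic form \cite{JS}, \cite{HS}. Its extensions to conical symplectic resolutions use sheaves of formal deformations or $\ZZ$-algebras \cite{GS}, \cite{KR}, \cite{DK}, \cite{BPW}. Our charts are ordinary finitely generated algebras, and Theorem \ref{main} requires neither a contracting torus action nor a symplectic resolution. The classical counterpart of Theorem \ref{weyl} for minuscule singularities is due to Krylov and Perunov \cite{KP}. The closest quantum results are in \cite{KPW} and \cite{KLLPW}. In \cite{KPW} the coproduct that splits off one monopole is identified with a localization of $Y_\mu$, with a weaker statement for the truncations. In \cite{KLLPW} the coproduct is shown to descend to the truncations for simply-laced $\g$, under a condition on the shifts.

Several tools are borrowed. We rely on the identification of $Y_m(r)$ with a quantized Coulomb branch \cite{BFN2}, \cite{We}, \cite{NW}. The bimodules that move the singularities come from \cite{BFN3}, \cite{Web}, and their description by residues follows \cite{GKV}, \cite{Kl}. The first half of the proof of Lemma \ref{morita} adapts the chamber method of \cite{Web}. The twist $J$ in Section 3 is a version of the one constructed in \cite{GTLW}.

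The paper is arranged in the following way. Section 2 gives two descriptions of $Y_m(r)$ and embeds it in a family in which the singularities can move. Section 3 constructs the charts and proves the main result, Theorem \ref{main}. Section 4 derives the consequences for tensor products and uses the geometry of the monopole spaces to obtain the covering by Weyl algebras.

\section{Two descriptions of the truncated Yangian}

We first fix the notation for shifted Yangians, following \cite[Section 2]{HZ}. Let $\alpha_i$, $i\in I$, be the simple roots of $\g$, where $I$ is totally ordered. Let $\rho$ be the half-sum of the positive roots. Normalize $d_i=(\alpha_i,\alpha_i)/2$ so that $\min d_i=1$, and put $d=\max d_i$ and $\delta_{ij}=\min(d_i,d_j)$.

For a coweight $\mu$, the algebra $Y_\mu$ is generated by the coefficients of
$$x_i^\pm(u)=\sum_{n\ge0}x^\pm_{i,n}u^{-n-1},\qquad
\xi_i(u)=\sum_p\xi_{i,p}u^{-p-1}=u^{\langle\mu,\alpha_i\rangle}\exp\sum_{k\ge0}h_{i,k}u^{-k-1},$$
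subject to Drinfeld's relations. We need the following consequences of these relations. The $h_{i,k}$ commute, and $[x^+_{i,n},x^-_{i,p}]=\xi_{i,n+p}$. The operator $\operatorname{ad}h_{j,k}$ acts on the $x^\pm_{i,n}$ as a polynomial, independent of $\mu$, in the index shift $\sigma:x^\pm_{i,n}\mapsto x^\pm_{i,n+1}$.

There are coproducts $\Delta:Y_{\mu'+\mu''}\to Y_{\mu'}\otimes Y_{\mu''}$ for all $\mu',\mu''$ \cite{FKPRW}. By the \emph{height} of a tensor we mean the height of the weight of its second factor. Then
\begin{gather}
\Delta x_i^+(u)=x_i^+(u)\otimes1+\cdots,\qquad
\Delta x_i^-(u)=1\otimes x_i^-(u)+\cdots,\nonumber\\
\Delta\xi_i(u)=\xi_i(u)\otimes\xi_i(u)+\cdots,\label{tri}\\
\Delta h_{i,1}=h_{i,1}\otimes1+1\otimes h_{i,1}-\sum_{\gamma>0}(\alpha_i,\gamma)\,x^-_\gamma\otimes x^+_\gamma .\label{h1}
\end{gather}
Here the dots stand for terms of greater height than the displayed one. The root vectors $x^\pm_\gamma$ are iterated commutators of the $x^\pm_{i,0}$, and the $h_{i,0}$ are primitive. See \cite[Section 2]{HZ}; formula \eqref{h1} passes from $Y_0$ to all shifts through the injective shift homomorphisms.

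Now take a finite set $\M=\bigsqcup_i\M_i$ of \emph{monopoles} and a finite set $\Sg=\bigsqcup_i\Sg_i$ of \emph{singularities}, both coloured by $I$. Put
$$m_i=|\M_i|,\qquad |m|=\sum_i m_i,\qquad \lambda=\sum_i|\Sg_i|\,\omega_i^\vee,\qquad \mu=\lambda-\sum_im_i\alpha_i^\vee .$$
Each point $a\in\M\sqcup\Sg$ carries a variable $w_a$. We write $d_a$ and $\delta_{ab}$ for the numbers attached to the colours of the points. Let
$$P=\CC[w_a],\qquad Z=\CC[w_b:b\in\Sg],\qquad W=\prod_i\mathfrak S(\M_i),\qquad \Lambda=P^W .$$
Let $L$ be the lattice of vectors $\nu=(\nu_a)$ with $\nu_a\in d_a\ZZ$ for $a\in\M$ and $\nu_a\in d\ZZ$ for $a\in\Sg$. The indicator vector of a set $S$ is denoted by $\one_S$. Put $(\beta^\nu f)(w)=f(w+\nu)$, and for $a\in\M$ let $\beta_a$ be the shift of $w_a$ by $d_a$.

Let $\mathcal O$ be obtained from $P$ by inverting all $w_a-w_b+c$ with $a\ne b$ in the same $\M_i$ and $c\in d_i\ZZ$. The finite sums $X=\sum_\nu X_\nu\beta^\nu$ with $X_\nu\in\mathcal O$ form a domain $\D$. For $k\in\delta\ZZ$ set
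$$[x;k]_\delta=\prod_{0\le j<k/\delta}\big(x+(j+\tfrac12)\delta\big),$$
which equals $1$ for $k\le0$. Let $Q_{ij}(u)=\prod_{b\in\M_j}[u-w_b-\frac{d_i}2;d_i]_{\delta_{ij}}$ if $i,j$ are adjacent, and $Q_{ij}=1$ otherwise.

Choose a splitting $\Sg=\Sg'\sqcup\Sg''$. Let $R_i'(u)$ and $R_i''(u)$ be the products of $u-w_b$ over $\Sg_i'$ and $\Sg''_i$. The homomorphism $\Phi:Y_\mu\to\D$ of \cite{GKLO}, \cite{BFN2}, \cite{NW} is
\begin{equation}\label{gklo}
\begin{aligned}
\xi_i(u)&\mapsto\frac{R'_i(u)R''_i(u)\prod_{j\ne i}Q_{ij}(u)}{\prod_{a\in\M_i}(u-w_a-\frac{d_i}2)(u-w_a+\frac{d_i}2)},\\
x_i^+(u)&\mapsto d_i^{-1/2}\sum_{a\in\M_i}\frac{R_i'(w_a-\frac{d_i}2)\prod_{j>i}Q_{ij}(w_a-\frac{d_i}2)}{(u-w_a+\frac{d_i}2)\prod_{b\in\M_i\setminus a}(w_a-w_b)}\,\beta_a^{-1},\\
x_i^-(u)&\mapsto-d_i^{-1/2}\sum_{a\in\M_i}\frac{R_i''(w_a+\frac{d_i}2)\prod_{j<i}Q_{ij}(w_a+\frac{d_i}2)}{(u-w_a-\frac{d_i}2)\prod_{b\in\M_i\setminus a}(w_a-w_b)}\,\beta_a .
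\end{aligned}
\end{equation}
The variables of \cite{GKLO} are $w_a-d_a/2$, with $\imath\hbar=1$. For $r\in\CC^\Sg$, the algebra $Y_m(r)$ is the image of $Y_\mu$ after the substitution $w_b=r_b$, $b\in\Sg$.

The second description uses oriented \emph{links} between points. Two monopoles of adjacent colours are joined by a link $a\to b$ directed from the larger colour to the smaller. A monopole $a$ and a singularity $b$ of the same colour are joined by $b\to a$ if $b\in\Sg'$, and by $a\to b$ if $b\in\Sg''$. For $\nu\in L$ put
$$e_\nu=\prod_{a\to b}[w_a-w_b;\nu_a-\nu_b]_{\delta_{ab}},\qquad
v_\nu=\prod_i\prod_{a,b\in\M_i}\ \prod_{\substack{c\in d_i\ZZ\\0\le c<\nu_a-\nu_b}}(w_a-w_b+c).$$

\begin{de}\label{defT}
$\T$ is the set of $X\in\D$ such that $X\Lambda\subset\Lambda$ and $X_\nu\in e_\nu\mathcal O$ for all $\nu$.
\end{de}

Since $e_{\nu+\nu'}$ divides $e_\nu\,\beta^\nu(e_{\nu'})$, each of the two conditions defines a subalgebra. By \eqref{gklo}, $\T$ contains $\Phi(Y_\mu)$.

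Let $h=w_a-w_b+c$ be one of the forms inverted in $\mathcal O$. Define $\nu^*$ by $\nu^*_a=\nu_b+c$ and $\nu_b^*=\nu_a-c$, leaving the other coordinates of $\nu$ unchanged. On the hyperplane $h=0$ the points $w+\nu$ and $w+\nu^*$ differ by the transposition of $a$ and $b$.

\begin{lem}\label{res}
An operator $X\in\D$ preserves $\Lambda$ if and only if it is $W$-invariant and, for all $h$ and $\nu$, the functions $hX_\nu$ and $X_\nu+X_{\nu^*}$ have no pole along $h=0$.
\end{lem}
{\it Proof.} For $f\in\Lambda$ the form $h$ divides $f(w+\nu)-f(w+\nu^*)$. This gives sufficiency.

Conversely, an element of $\D$ is determined by its action on $\Lambda$, so $X$ is $W$-invariant. For $\pi\ne\nu,\nu^*$ choose $f\in\Lambda$ such that $h$ does not divide $f(w+\nu)-f(w+\pi)$. The operator $Xf-f(w+\pi)X$ maps $\Lambda$ to $P$ and has no term $\beta^\pi$. Its coefficients at $\nu$ and $\nu^*$ are those of $X$, multiplied by polynomials that are prime to $h$ and congruent modulo $h$. Repeat this until only $\nu$ and $\nu^*$ remain, and apply the result to $1$. If $\nu=\nu^*$, we see that $X_\nu$ has no pole. Otherwise we get $gX_\nu+g^*X_{\nu^*}\in P$ with $g\equiv g^*\not\equiv0$ modulo $h$. One more step, with $\pi=\nu^*$ and $f$ the sum of the squares of all variables, multiplies the coefficient at $\nu$ by $2(\nu_a-\nu_b-c)h$. Hence the poles are at most simple, and they cancel in the sum. \qed

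It follows that $\T=\bigoplus_\kappa\T_\kappa$ is graded by $\kappa=\nu|_\Sg$. We call $\kappa$ the \emph{grade}. The algebra $Z$ is central in $\T_0$.

It also follows that the orientations are immaterial. To reverse a $W$-orbit of links, multiply each $X_\nu$ by $G(w)/G(w+\nu)$. Here $G$ is the product over that orbit of $\delta^{x/\delta}\Gamma(x/\delta+\frac12)$, with $x=w_a-w_b$ and $\delta=\delta_{ab}$. Since $G$ is $W$-invariant, this preserves the conditions of Lemma \ref{res}. It turns $e_\nu$ into the new $e_\nu$ up to sign. These isomorphisms identify the maps \eqref{gklo} for different splittings of $\Sg$.

Let $W_\nu$ be the stabilizer of $\nu$, and let $0\neq f\in P^{W_\nu}$. We call $X\in\T$ a \emph{standard operator of type} $(\nu,f)$ if its support lies in the convex hull of $W\nu$, if $X_\nu=fe_\nu/v_\nu$, and if $\deg X_\pi\le\deg X_\nu$ for all $\pi$. Suppose that $\nu$ and $\nu'$ are \emph{similarly ordered}, that is, $(\nu_a-\nu_b)(\nu'_a-\nu'_b)\ge0$ for all $a,b$. Then the factors $e_\nu$ and $v_\nu$ multiply exactly, and so
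\begin{equation}\label{mult}
\text{type }(\nu,f)\ \cdot\ \text{type }(\nu',f')\ \text{ is standard of type }\ (\nu+\nu',\,f\beta^\nu(f')).
\end{equation}

\begin{prop}\label{lead}
(i) If $X\in\T$ and $\nu$ has maximal Euclidean norm in the support of $X$, then $X_\nu\in P^{W_\nu}e_\nu/v_\nu$.

(ii) Standard operators of all types exist, and they span $\T$.

(iii) $\T_0=Z\,\Phi(Y_\mu)$, and $Y_m(r)=\T_0/\mm_r\T_0$, where $\mm_r\subset Z$ is the ideal of the point $r$.
\end{prop}
{\it Proof.} By Lemma \ref{res}, a pole of $X_\nu$ along $h=0$ is simple, and it requires $\nu^*\ne\nu$ to lie in the support. Since $|\nu^*|^2-|\nu|^2=2c(c-\nu_a+\nu_b)$, this forces $h$ to divide $v_\nu$. No such $h$ divides $e_\nu$, so (i) holds. By induction on the norm we obtain the following \emph{spanning principle}. A subspace of $\T$ is all of $\T$ if, for every $(\nu,f)$, it contains an operator supported in the convex hull of $W\nu$ with coefficient $fe_\nu/v_\nu$ at $\nu$. The same holds in each grade separately.

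We now use the theorem that $Z\Phi(Y_\mu)$ is the quantized Coulomb branch at $\hbar=1$ (\cite[Theorem A]{We} for simply-laced $\g$, \cite[Section 5]{NW} in general). The Coulomb branch is filtered by the orbits $W\nu$ with $\nu|_\Sg=0$, and the associated graded pieces are free of rank one over $P^{W_\nu}$ (\cite[Section 6(i)]{BFN1}, \cite[Section 2]{NW}). By fixed point localization, a homogeneous class lifting $f$ becomes a difference operator supported in the convex hull of $W\nu$. Its coefficients are homogeneous of one degree in $(w,\hbar)$. The coefficient at $\nu$ is $f$ times a ratio of Euler classes of degree $\deg e_\nu-\deg v_\nu$. By (i) this ratio is a constant multiple of $e_\nu/v_\nu$. Thus $Z\Phi(Y_\mu)$ contains standard operators of all types with $\nu|_\Sg=0$, and it equals $\T_0$.

Take one $\nu$ from each such orbit, and let $f$ run through a basis of $\CC[w_a:a\in\M]^{W_\nu}$. This gives a $Z$-basis of $\T_0$ whose leading terms stay independent at $w_b=r_b$. Hence (iii) holds.

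For a general $\nu$, let $c_1<\dots<c_p$ be its values on $\Sg$. Cut $\nu$ into similarly ordered layers, $\nu=c_1\one_{\M\sqcup\Sg}+\nu^0+\dots+\nu^p$, where coordinatewise
$$\nu^0=\min(\nu-c_1,0),\qquad \nu^j=\min\big(\max(\nu-c_j,0),\,c_{j+1}-c_j\big),\qquad c_{p+1}=\infty .$$
The simultaneous shift of all variables by $c_1$ lies in $\T$. The layers $\nu^0$ and $\nu^p$ vanish on $\Sg$. In any other layer each singularity has the lowest or the highest possible value. Put it in $\Sg'$ in the first case and in $\Sg''$ in the second. Then its links contribute nothing to $e_\pi$ for $\pi$ in the convex hull of $W\nu^j$. So standard operators for this layer are obtained from those for $\Sg=\emptyset$ by multiplying by elements of $Z$ and by a shift of the singularities. They stay standard when the orientation is restored. Finally, power sums show that the rings $P^{W_{\nu^j}}$ generate $P^{W_\nu}$. Now (ii) follows from \eqref{mult} by induction on $\deg f$. \qed

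\section{Construction of the covering}

In this section we construct the charts and prove that they form a covering. We begin with the description of a single chart, and postpone its proof to the end of the section.

Fix $\Sg=\Sg'\sqcup\Sg''$. For $n=(n_i)$ with $0\le n_i\le m_i$, split $\M=\M'\sqcup\M''$ with $|\M_i''|=n_i$. Objects attached to $(\M',\Sg')$ get one prime, and those attached to $(\M'',\Sg'')$ get two. Thus $\Phi'$ contains only the polynomials $R_i'$, and $\Phi''$ only the $R_i''$.

Choose a standard operator $s_n^\circ$ of type $(d\one_{\M''},1)$ in the algebra without singularities, and put
$$s_n=s_n^\circ\,\beta^{d\one_{\Sg''}}\in\T,\qquad \Theta=\beta^{d\one_{\M''\sqcup\Sg''}}\in\T'\otimes\T''.$$
With our orientations, $s_n$ is standard of type $(d\one_{\M''\sqcup\Sg''},1)$. The element $\Theta$ is invertible.

\begin{prop}\label{chart}
There is an injective homomorphism $\Psi:\T\to\T'\otimes\T''$ that preserves the grade, is the identity on $Z$, and has the following properties.

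(a) $\Psi\Phi=(\Phi'\otimes\Phi'')\Delta$.

(b) $\Psi(s_n)$ is a nonzero scalar multiple of $\Theta$.

(c) Every element of $\T'\otimes\T''$ can be written as $\Theta^{-k}\Psi(X)$, and also as $\Psi(\tilde X)\Theta^{-k}$, with $k\ge0$.
\end{prop}

Let $r'$ and $r''$ be the restrictions of $r$ to $\Sg'$ and $\Sg''$. In grade zero the proposition shows that the coproduct induces maps
$$\Delta_n:\ A=Y_m(r)\longrightarrow B_n=Y_{m-n}(r')\otimes Y_n(r'').$$
Put $N=d(\langle\lambda,\rho\rangle+1)$, a number independent of $m$. For complex numbers $x,y$ we write $x\succ y$ if either $x-y\notin\frac12\ZZ$ or $x-y\ge N$.

\begin{te}\label{main}
Let $\g$ be any simple Lie algebra and $m$ any charge. Suppose that $r_a\succ r_b$ for all $a\in\Sg'$ and $b\in\Sg''$.

(i) Each $\Delta_n$ is a flat epimorphism: $B_n$ is flat as a right $A$-module, and the multiplication $B_n\otimes_AB_n\to B_n$ is bijective.

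(ii) For every left $A$-module $V$, the map $V\to\bigoplus_nB_n\otimes_AV$ is injective. Thus $B=\prod_nB_n$ is faithfully flat over $A$. The functor $B\otimes_A-$ is an equivalence from the category of all left $A$-modules to the category of $B$-modules with descent data, that is, of comodules over $B\otimes_AB$.

If instead $r_b\succ r_a$ for all $a\in\Sg'$ and $b\in\Sg''$, the same statements hold with left and right exchanged.
\end{te}
{\it Proof.} Let $\kappa=d\one_{\Sg''}$. Write $\T_k$ for $\T_{k\kappa}$ and $\mm_k$ for $\mm_{r-k\kappa}$, so that $\T_k\mm_l=\mm_{k+l}\T_k$. Lemma \ref{morita} below applies at all the points $r-k\kappa$ with $k\ge0$. By induction on $k$ it gives
\begin{equation}\label{unit}
1\in\T_k\T_{-k}+\mm_k\T_0,\qquad 1\in\T_{-k}\T_k+\mm_0\T_0\qquad(k\ge0).
\end{equation}
Fix $n$, put $s=s_n$, and identify $\T$ with its image under $\Psi$. By Proposition \ref{chart}, $\T_0'\otimes\T''_0$ is the increasing union of the spaces $s^{-k}\T_k$. Hence, as a right $A$-module,
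\begin{equation}\label{colim}
B_n=\varinjlim_k\ \T_k/\T_k\mm_0,
\end{equation}
where the transition maps are left multiplication by $s$.

Choose $x_j\in\T_k$ and $y_j\in\T_{-k}$ with $\sum_jx_jy_j\equiv1$ modulo $\mm_k$. For $X\in\T_k$ we have $X\equiv\sum_jx_j(y_jX)$ modulo $\T_k\mm_0$. By the dual basis lemma, $\T_k/\T_k\mm_0$ is a projective right $A$-module. Therefore $B_n$ is flat.

Let $b\in B_n$ be the class of $s^{-k}X$. Let $a_j\in A$ and $b_j\in B_n$ be the classes of $y_js^k$ and $s^{-k}x_j$. Then $\sum_jb_ja_j=1$, and $a_jb$ is the image of $y_jX\in\T_0$. In $B_n\otimes_AB_n$ we get
$$1\otimes b=\sum_jb_j\otimes a_jb=\sum_jb_ja_jb\otimes1=b\otimes1 .$$
This proves (i).

Suppose that $v\in V$ vanishes in every $B_n\otimes_AV$. By \eqref{colim} there is $j$ such that $s_n^j\otimes v=0$ in $\T_j\otimes_{\T_0}V$ for all $n$. By Lemma \ref{cover} below, $X\otimes v=0$ for all $X\in\T_k$ when $k$ is large. Hence $\T_{-k}\T_kv=0$, and $v=0$ by \eqref{unit}. The functor $B\otimes_A-$ is thus exact and faithful, and Beck's theorem gives the equivalence.

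The opposite version is proved in the same way, using the fractions $Xs^{-k}$ and the points $r+k\kappa$. It remains to establish the two lemmas and Proposition \ref{chart}. \qed

\begin{lem}\label{cover}
Let $j\ge1$, and let $\kappa$ be a grade with $\kappa_b-\kappa_a\ge(|m|+1)(j+1)d$ for all $a\in\Sg'$, $b\in\Sg''$. Then $\T_\kappa$ is contained in $\sum_n\T s_n^j$ and in $\sum_ns_n^j\T$.
\end{lem}
{\it Proof.} Let $\nu|_\Sg=\kappa$. Between the values of $\nu$ on $\Sg'$ and its values on $\Sg''$ there is an open interval of length $(j+1)d$ that contains no coordinate of $\nu$. Let $S$ be the set of points whose coordinates lie above this interval, and let $n$ count the monopoles in $S$. The vector $\nu^1=\nu-jd\one_S$ has exactly the same ordering of coordinates as $\nu$. By \eqref{mult}, products of $s_n^j$ with standard operators for $\nu^1$, on either side, give all the types $(\nu,f)$. The spanning principle completes the proof. \qed

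\begin{lem}\label{morita}
Suppose that for all $a\in\Sg'$, $b\in\Sg''$ either $r_a-r_b\notin\frac12\ZZ$ or $|r_a-r_b|\ge N$. Let $\kappa=\pm d\one_{\Sg''}$. Then the ideal $\mathcal I=\T_\kappa\T_{-\kappa}+\mm_r\T_0$ equals $\T_0$.
\end{lem}
{\it Proof.} First let $\mu$ be dominant. Then $|m|=\langle\lambda-\mu,\rho\rangle\le\langle\lambda,\rho\rangle$, so $d(|m|+1)\le N$.

Let $\partial:P\to\Lambda$ be antisymmetrization over $W$ followed by division by the Vandermonde product. This map is surjective and $\Lambda$-linear. There are dual $\Lambda$-bases $u_j,u_j^*$ of $P$ with $\sum_ju_j\partial(u_j^*f)=f$ for all $f$. For $\nu|_\Sg=\kappa$ and $f\in P$, consider the maps
$$g\mapsto\partial\big(fe_\nu\beta^\nu(u_jg)\big),\qquad g\mapsto\partial\big(u_j^*e_{-\nu}\beta^{-\nu}(g)\big)\qquad(g\in\Lambda).$$
They are given by elements of $\T_\kappa$ and $\T_{-\kappa}$. The sum over $j$ of their composites is multiplication by $\partial(f\pi_\nu)$, where $\pi_\nu=e_\nu\beta^\nu(e_{-\nu})$. By the Nullstellensatz it suffices to show that the $\pi_\nu$ have no common zero $\gamma$ with $\gamma|_\Sg=r$.

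Given $\gamma$, join two points $a,b$ when $\gamma_a-\gamma_b\in\frac12\ZZ$ and $|\gamma_a-\gamma_b|<d$. A shortest path from $\Sg'$ to $\Sg''$ would have at most $|m|+1$ edges, contrary to the hypothesis. So the union $S$ of the components that meet $\Sg''$ is disjoint from $\Sg'$. Take $\nu=\pm d\one_S$. Every factor of $\pi_\nu$ has the form $w_a-w_b+c$ with $c\in\frac12\ZZ$, $|c|<d$, and exactly one of $a,b$ in $S$. Hence $\pi_\nu(\gamma)\ne0$.

The remaining cases follow by induction on $|m|$. Let $\langle\mu,\alpha_i\rangle<0$, so that $m_i>0$. Apply Proposition \ref{chart} to an auxiliary splitting whose first group consists of a single monopole of colour $i$ and no singularities. Put $x=\Phi(x^+_{i,0})$. By \eqref{gklo} and \eqref{mult}, the element $s_n$ for this splitting can be taken proportional to $x^{d/d_i}\beta^{d\one_{\M\sqcup\Sg}}$. The second factor is a unit of $\T$ that commutes with $x$. So the elements of $\T''$ are both left and right fractions over $\T$, with powers of $x$ as denominators.

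By induction, $1\in\T''_\kappa\T''_{-\kappa}+\mm_r\T_0''$. Multiplying on both sides by a high power of $x$ gives $x^k\in\mathcal I$ for some $k$. For $p=-\langle\mu,\alpha_i\rangle-1\ge0$ we have $[x^+_{i,0},x^-_{i,p}]=\xi_{i,p}=1$. Commuting $x^k$ with $\Phi(x^-_{i,p})$ a total of $k$ times gives $1\in\mathcal I$. \qed

{\it Proof of Proposition \ref{chart}.} We move the two groups apart by a distance $t$ and expand at $t=\infty$. Let $\tau_t$ add $t$ to the variables of $\M''\sqcup\Sg''$, and let $\widehat\D=(\D'\otimes\D'')((t^{-1}))$. Give $\beta^\nu$ the height $-\sum_{b\in\M''}\nu_b/d_b$, in agreement with Section 2.

Lemma \ref{res} and Proposition \ref{lead}(i) apply word for word to $\D'\otimes\D''$, with the group $W'\times W''$ and the factors $e'_\nu e''_\nu$ and $v'_\nu v''_\nu$. Hence $\T'\otimes\T''$ is described by the two conditions of Definition \ref{defT}, and it obeys the spanning principle.

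\smallskip
{\it Step 1: the twist.} Put
$$G(w)=\prod\Gamma\Big(\frac{w_b-w_a}{d_a}\Big)\Big/\prod\Gamma\Big(\frac{w_b-w_a}{\delta_{ab}}+\frac12\Big).$$
In both products $a\in\M'$ and $b\in\M''$. The first runs over pairs of the same colour, the second over links $b\to a$. For a character $\varepsilon$ of $L$, the functions $g_\nu=\varepsilon(\nu)G(w+\nu)/G(w)$ are rational. The formula
$$\eta(f\beta^\nu)=\tau_t(fg_\nu)\,\beta^\nu$$
defines an injective homomorphism $\eta:\D\to\widehat\D$.

Consider in \eqref{gklo} the terms of $\Phi(x_i^+)$ with $a\in\M'$ and the terms of $\Phi(x_i^-)$ with $a\in\M''$. In these terms $g_\nu$ cancels, up to a constant, all factors that involve both groups. Choose $\varepsilon$, trivial on shifts of the singularities, so that these constants equal $1$. Set $\psi_t=\tau_t(\Phi'\otimes\Phi'')\Delta$. By \eqref{tri},
\begin{equation}\label{low}
\begin{gathered}
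\eta\Phi\text{ and }\psi_t\text{ agree in height $0$ on $\xi_i(u)$ and $x_i^+(u)$,}\\
\text{and in height $-1$ on $x_i^-(u)$.}
\end{gathered}
\end{equation}

Since the Cartan matrix is invertible, there are linear combinations $p_{j,k}$ of the $h_{i,l}$, $l<k$, with $\Phi(p_{j,k})\in\sum_{a\in\M_j}w_a^k+Z$. Their coefficients do not depend on $\M$ or $\Sg$. The polynomial in $\sigma$ by which $\operatorname{ad}p_{j,k}$ acts can therefore be read off from \eqref{gklo}. We find that $p_{j,k}$ commutes with $x^\pm_{i,l}$ for $j\ne i$, and that
\begin{equation}\label{pk}
[p_{i,k},x^\pm_{i,l}]=\pm\big((\sigma+\tfrac{d_i}2)^k-(\sigma-\tfrac{d_i}2)^k\big)x^\pm_{i,l}.
\end{equation}
Let $q=\sum_{a\in\M}w_a^2/2d_a$ and $Q=\tau_t(q)$. By \eqref{h1},
$$\psi_t\Big(\sum_jp_{j,2}/2d_j\Big)\in Q+\Omega+Z[t],$$
where $\Omega$ is a linear combination of the elements $\Phi'(x_\gamma^-)\otimes\Phi''(x^+_\gamma)$. By \eqref{gklo}, $\Omega$ involves neither $t$ nor the singularities. Its height components $\Omega_l$ have $1\le l\le l_0$, where $l_0$ is the height of the highest root.

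On elements of height $k$ the operator $\operatorname{ad}Q$ equals $kt+\operatorname{ad}q$, which is invertible for $k\ne0$. So there is a unique $J=1+J_1+J_2+\cdots$, with $J_k$ of height $k$, such that $(Q+\Omega)J=JQ$. Explicitly,
\begin{equation}\label{J}
J_k=-(kt+\operatorname{ad}q)^{-1}\sum_l\Omega_lJ_{k-l}.
\end{equation}
Thus $J_k=O(t^{-k/l_0})$ and $J\in1+t^{-1}(\T'\otimes\T'')[[t^{-1}]]$. The series $J$ does not involve the singularities. Define $\Psi_t(X)=J\eta(X)J^{-1}$.

\smallskip
{\it Step 2: proof of (a).} We claim that $\varphi=J^{-1}\psi_tJ$ equals $\eta\Phi$. The elements $\varphi(\xi_{i,p})$ commute with $Q$, so they have height $0$. Conjugation by $J$ does not change the component of lowest height. Hence $\varphi(\xi_{i,p})=\eta\Phi(\xi_{i,p})$ by \eqref{tri} and \eqref{low}.

Write $\tilde w=\tau_t(w)$, and suppose that $\beta^\nu$ occurs in $\varphi(x_i^+(u))$. By \eqref{pk} with $k=2$, the shift $\sigma$ multiplies its coefficients by an element $z\in P[t]$. The relations for all $j$ and $k$ then compare the power sums of $\tilde w$ and $\tilde w+\nu$. They show that $\nu$ is supported on $\M_i$ and that, as multisets,
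$$\{\tilde w_a\}_{a\in\M_i}\cup\{z-\tfrac{d_i}2\}=\{\tilde w_a+\nu_a\}_{a\in\M_i}\cup\{z+\tfrac{d_i}2\}.$$
The $\tilde w_a$ are independent variables, so $\beta^\nu=\beta_a^{-1}$ and $z=\tilde w_a-d_i/2$ for some $a$. The same argument applies to $x_i^-$. Therefore
$$\varphi(x^+_{i,l})=\sum_{a\in\M_i}(\tilde w_a-\tfrac{d_i}2)^lE_a\beta_a^{-1},\qquad
\varphi(x^-_{i,l})=\sum_{a\in\M_i}(\tilde w_a+\tfrac{d_i}2)^lF_a\beta_a,$$
with $E_a,F_a$ in the domain $(\mathcal O'\otimes\mathcal O'')((t^{-1}))$. The map $\eta\Phi$ has the same form. By \eqref{low}, the two maps have the same nonzero $E_a$ for $a\in\M'$ and the same nonzero $F_a$ for $a\in\M''$. The coefficients of $\beta^0$ in the relations $[x^+_{i,l},x^-_{i,0}]=\xi_{i,l}$ form a Vandermonde system with nodes $\tilde w_a\pm d_i/2$. It determines every product $E_a\,\beta_a^{-1}(F_a)$. So the remaining coefficients agree as well, and $\Psi_t\Phi=\psi_t$.

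If $\Sg=\emptyset$, then $\T=\Phi(Y_\mu)$. Hence $\Psi_t=\tau_t\Psi$ on $\T$ for a homomorphism $\Psi:\T\to\T'\otimes\T''$. In general, an element $X\in\T$ is a sum of elements of the algebra without singularities, multiplied by elements of $Z$ and by shifts of the singularities. On the last two kinds of factors $\Psi_t=\tau_t$. So again $\Psi_t(X)=\tau_t\Psi(X)$ is a polynomial in $t$, and $\Psi(X)$ preserves $\Lambda'\otimes\Lambda''$. The coefficients of $J^{\pm1}$ and $\eta(X)$ satisfy the condition of divisibility by $e'_\nu e''_\nu$, and hence so does $\Psi(X)$. Thus $\Psi(X)\in\T'\otimes\T''$. The map $\Psi$ is injective because $\eta$ is.

\smallskip
{\it Step 3: proof of (b).} We may assume $\Sg=\emptyset$. Let $\nu^0=d\one_{\M''}$ and $m'=m-n$. Let $Ut^e$ be the leading term of the polynomial $\Psi_t(s_n)$, so $e\ge0$ and $U\in\T'\otimes\T''$. Since $J=1+O(t^{-1})$, it is also the leading term of $\eta(s_n)$. In particular, $U$ is supported in the convex hull of $W\nu^0$.

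Choose $\nu$ in the support of $U$ as far as possible from $\nu^0$. Write $D(\nu)=\deg e_\nu-\deg v_\nu$. Proposition \ref{lead}(i), applied to $U\Theta^{-1}$, and the degree condition on $s_n$ give
\begin{equation}\label{deg}
D'(\nu)+D''(\nu)+e\ \le\ \deg U_\nu+e\ \le\ D(\nu^0)+\deg g_\nu .
\end{equation}
To compute both sides, introduce the bilinear form
$$\chi(k,l)=\sum_i\frac{k_il_i}{d_i}-\sum_{i>j\text{ adjacent}}\frac{k_il_j}{\delta_{ij}}.$$
The number $\chi(k,k)$ is half the squared length of $\sum_ik_i\alpha_i^\vee$, so it is positive for $k\ne0$. For $0<x<d$, let $k(x)$ count by colour the $a\in\M'$ with $\nu_a>x$, and let $l(x)$ count the $b\in\M''$ with $\nu_b\le x$. With all integrals taken over $(0,d)$,
\begin{align*}
D'(\nu)&=-\int\chi(k,m'-k),& D''(\nu)&=-\int\chi(n-l,l),\\
D(\nu^0)&=-\int\chi(n,m'),& \deg g_\nu&=\int\big(\chi(n-l,m')-\chi(n,k)\big).
\end{align*}
The vectors $\nu$ and $\nu^0$ have the same sum of coordinates in each colour, so $\int k=\int l$. The linear terms in \eqref{deg} therefore cancel, leaving
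$$0\le e\le-\int\big(\chi(k,k)+\chi(l,l)\big).$$
Hence $e=0$ and $\nu=\nu^0$, and $U_\nu$ is a polynomial of degree $0$. This proves (b).

\smallskip
{\it Step 4: proof of (c).} For $X\in\T$ we have $\Theta^k\Psi(X)\Theta^{-k}=\Psi_{kd}(X)$, which is a polynomial in $k$. By interpolation, its values for $k\le0$ span the same space as its values for $k\ge0$. This space is also the span of the coefficients of $\Psi_t(X)$. It follows that the left fractions $\Theta^{-k}\Psi(X)$ and the right fractions $\Psi(X)\Theta^{-k}$ form one and the same subalgebra $C$, and that $\Psi_t(\T)\subset C[t]$.

Now $\Psi_t(q)=Q+\Omega$. Its coefficient of $t$ is $\sum_{b\in\M''}w_b/d_b$, whose adjoint action measures the height. So $C$ is graded by height, and it contains $q$ and all the $\Omega_l$. By \eqref{J}, $J^{\pm1}\in C[[t^{-1}]]$, and therefore $\eta(\T)\subset C((t^{-1}))$.

We apply the spanning principle to $C$. Take $\nu\in L$ and a polynomial $f$ invariant under the stabilizer of $\nu$ in $W'\times W''$. After multiplication on the right by a power of $\Theta$, we may assume that all coordinates of $\nu$ in the second group exceed those in the first. Then this stabilizer is $W_\nu$. Let $X\in\T$ be standard of type $(\nu,f)$. The component of $\eta(X)$ of lowest height is supported in the convex hull of $(W'\times W'')\nu$. The function $g_\nu$ cancels all factors of $e_\nu/v_\nu$ that involve both groups. So the coefficient at $\nu$ is a nonzero constant times $\tau_t(f)\,e'_\nu e''_\nu/v'_\nu v''_\nu$. The coefficient of $t^0$ in this component is the required element of $C$. Hence $C=\T'\otimes\T''$. \qed

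Let us illustrate the theorem in the smallest case: $\g=\mathfrak{sl}(2)$, with one monopole and one singularity in each group. Here $A$ is a central quotient of $U(\mathfrak{sl}(2))$, and $B_0$ and $B_1$ are copies of the first Weyl algebra. The maps $\Delta_0$ and $\Delta_1$ restrict twisted differential operators on $\mathbb P^1$ to the two affine charts. Flatness fails when $r'-r''$ is a negative integer, so some ordering condition is necessary. The example also shows that our constant $N$ is not optimal. We do not determine the optimal condition in general.

\section{Tensor products and the monopole moduli spaces}

We now turn to the consequences of the covering, first for representations and then for the quantized monopole spaces themselves. The following two statements extend to arbitrary modules some familiar properties of ordered tensor products of highest weight modules (compare \cite{Ka}, \cite{HZ}). Write $V(t)$ for the module $V$ with the spectral parameter shifted by $t$.

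\begin{cor}
Given $r'$ and $r''$, there is a finite set of values of $t$ outside which the following holds. For all charges $m',m''$, all $Y_{m'}(r')$-modules $U',V'$ and all $Y_{m''}(r'')$-modules $U'',V''$,
$$\operatorname{Hom}_{Y_{\mu'+\mu''}}\big(U'\otimes U''(t),V'\otimes V''(t)\big)=\operatorname{Hom}_{Y_{\mu'}\otimes Y_{\mu''}}(U'\otimes U'',V'\otimes V'').$$
The corresponding equality holds for all $\operatorname{Ext}$ groups over the truncated algebras.
\end{cor}
{\it Proof.} Apply Theorem \ref{main} to $r'$ and $r''+t$. Its first hypothesis fails only on finitely many arithmetic progressions directed towards $+\infty$. Its second hypothesis fails only on finitely many directed towards $-\infty$. The intersection of these two sets is finite. Outside it the coproduct is an epimorphism that is flat on one side. Restriction along such a map preserves $\operatorname{Hom}$ and all $\operatorname{Ext}$ groups \cite[Theorem 4.4]{GL}. \qed

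\begin{cor}\label{socle}
Let $r_a\succ r_b$ for all $a\in\Sg'$, $b\in\Sg''$. In a simple $B_n$-module, any two nonzero $A$-submodules have nonzero intersection. Every simple $A$-module is the unique simple $A$-submodule of a simple $B_n$-module, for some $n$.
\end{cor}
{\it Proof.} The functor $B_n\otimes_A-$ is exact, and $B_n\otimes_AU=U$ for every $B_n$-module $U$. So this functor sends an $A$-submodule $K\subset U$ to $B_nK$, and it preserves intersections. This gives the first assertion.

A simple $A$-module $V$ embeds in $U=B_n\otimes_AV$ for some $n$. If $K\subset U$ is a nonzero $B_n$-submodule, then $B_n(K\cap V)=K$. Hence $K\supset V$ and $K=U$. \qed

To pass to the classical limit, give $f\beta^\nu$ the degree $\deg f-\frac12\sum_{a\to b}(\nu_a-\nu_b)/\delta_{ab}$. Commutators lower this degree by at least $1$, so $\gr\T$ is commutative. Let $Z_+\subset Z$ be the ideal of the origin. We use three known facts.
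\begin{enumerate}
\item The algebra $\gr Y_m(r)=\gr\T_0/(Z_+)$ is the ring of functions on the generalized slice $\Wb^\lambda_\mu$ \cite{BFN2}, \cite{We}, \cite{NW}. For $\lambda=0$ this slice is the space of based maps of degree $m$ from $\mathbb P^1$ to the flag manifold, the monopole space of \cite{GKLO}.
\item The weight grading corresponds to the action of the maximal torus $T$. This action has a fixed point if and only if $\mu$ is a weight of the irreducible representation $V(\lambda)$ of the Langlands dual algebra \cite{Kr}.
\item If $\g$ is simply-laced and $\lambda$ is minuscule, then $\Wb^\lambda_\mu$ is smooth and symplectic \cite{MW}.
\end{enumerate}

A standard operator of type $(\nu,1)$ with $\nu|_\Sg=0$ has degree
$$\frac12\int_{\mathbb R}\big((\mu,k(x))+(k(x),k(x))\big)\,dx ,$$
where $k(x)$ is the sum of the simple coroots of the monopoles $a$ for which $x$ lies between $0$ and $\nu_a$. For $\nu\ne0$ this is positive if $\mu$ is dominant. It is also positive if $\mu$ is conjugate to a minuscule coweight, because then $|\mu+k|\ge|\mu|$ on the coroot lattice. In both cases $\Wb^\lambda_\mu$ is a cone.

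Number the singularities $1,\dots,p$, and let $\lambda_1,\dots,\lambda_p$ be the fundamental coweights given by their colours. Split them off one at a time, starting with the first. Each decomposition $\mathbf m=(m^1,\dots,m^p)$ of $m$ gives an iterated coproduct
$$\Delta_{\mathbf m}:Y_m(r)\longrightarrow B_{\mathbf m}=Y_{m^1}(r_1)\otimes\dots\otimes Y_{m^p}(r_p).$$
Call $\mathbf m$ \emph{essential} if $\lambda_a-\sum_im^a_i\alpha_i^\vee$ is a weight of $V(\lambda_a)$ for every $a$.

\begin{te}\label{weyl}
Suppose that $r_a\succ r_b$ for all $a<b$.

(i) The maps $\Delta_{\mathbf m}$ are flat epimorphisms and form a faithfully flat family.

(ii) If $\mu$ is dominant, the essential $\mathbf m$ already give a faithfully flat family.

(iii) If moreover $\g$ is simply-laced and all $\lambda_a$ are minuscule, then each essential $B_{\mathbf m}$ is the Weyl algebra of differential operators on $\CC^{|m|}$.
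\end{te}
{\it Proof.} Part (i) follows by repeated application of Theorem \ref{main}. For (ii) we may assume $p\ge2$. We assemble the classical limits of the charts into one variety and locate its fixed points.

First we check that $\Psi$ respects degrees. Put $\deg t=1$, and assign to $\beta^\nu\in\widehat\D$ its degree in $\D$ minus $\deg g_\nu$. Then $\eta$ preserves degrees. On $\T'\otimes\T''$ this assignment differs from the usual one by a linear function of the weights and grades, so it gives the same algebra $\gr(\T'\otimes\T'')$.

By \eqref{gklo}, the degrees of $\Phi(x^+_{i,0})$ and $\Phi(x^-_{i,0})$ add up to $\langle\mu,\alpha_i\rangle+2$ when $m_i>0$. The same holds for $\Phi'$ and $\Phi''$. With \eqref{low}, this shows that $\Phi'(x^-_{i,0})\otimes\Phi''(x^+_{i,0})$ has degree at most $2$. Taking commutators gives $\deg\Omega\le2$. Now conjugate $Q+\Omega$ to $Q$ one height at a time. Since $(kt+\operatorname{ad}q)^{-1}$ lowers degrees by $1$, this expresses $J$ as a product of exponentials of elements of degree at most $1$. Hence conjugation by $J$ preserves degrees, and so does $\Psi$. By Proposition \ref{chart},
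\begin{equation}\label{grloc}
\gr(\T'\otimes\T'')=(\gr\T)[s_n^{-1}].
\end{equation}

The induction behind the spanning principle writes an operator as a sum of standard operators of no greater degree. So Lemma \ref{cover} holds in $\gr\T$. Moreover, $\gr\T$ is finitely generated. Indeed, the lattice points in each closed chamber of the hyperplanes $\nu_a=\nu_b$ form a finitely generated monoid, each $P^{W_\nu}$ is finite over $\Lambda$, and \eqref{mult} applies within a chamber, as in \cite[Proposition 6.8]{BFN1}.

Let $\T^{\mathbf m}$ be the target of the iterated map $\Psi$, a tensor product of $p$ algebras. We claim that there are a grade $\kappa$ with $\kappa_1<\dots<\kappa_p$ and weight vectors $\sigma_{\mathbf m}\in\T_\kappa$, invertible in $\T^{\mathbf m}$, such that
\begin{equation}\label{sigma}
\T^{\mathbf m}=\bigcup_j\sigma_{\mathbf m}^{-j}\T .
\end{equation}
We construct them by induction on $p$, starting from $\sigma=1$ for $p=1$. They will be invariant under simultaneous translation of all variables. Note that $\Psi$ commutes with such translations, because $\eta$ does and $J$ is invariant.

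Let $\sigma''\in\T''$ be the element already constructed for $(m^2,\dots,m^p)$. It commutes with $\Theta$. Choose $k$, the same for all $\mathbf m$, such that $X=\Theta^k\sigma''$ lies in $\T$, and put $\sigma_{\mathbf m}=\Theta X$. Given $y\in\T^{\mathbf m}$, choose $l$ with $y_1=(\sigma'')^ly\in\T'\otimes\T''$. Then $\sigma_{\mathbf m}^jy=X^{j-l}\Theta^{j+kl}y_1$ lies in $\T$ for large $j$. This proves the claim.

Consider
$$\mathcal X=\operatorname{Proj}\bigoplus_{k\ge0}\gr\T_{k\kappa}/(Z_+),$$
which is projective over the cone $\Wb^\lambda_\mu$. By \eqref{grloc} and \eqref{sigma}, the open set $\sigma_{\mathbf m}\ne0$ is $\operatorname{Spec}\gr B_{\mathbf m}$, a product of $p$ slices. These open sets cover $\mathcal X$. To see this, suppose that an element of strictly increasing grade is nonzero at a point of $\operatorname{Spec}\gr\T/(Z_+)$. Lemma \ref{cover}, applied to a power of this element, shows that some $s_n$ is nonzero there. By \eqref{grloc}, some element of $\gr\T''$ of strictly increasing grade is then nonzero there, and we continue by induction.

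The complement of the essential open sets is closed, and it is stable under $T$ and under the $\CC^\times$ defined by the degree. Suppose it is nonempty. Then it meets the projective fibre over the vertex of the cone, so it contains a $T$-fixed point. This point lies in some $\operatorname{Spec}\gr B_{\mathbf m}$. Every factor of that product then has a fixed point, so $\mathbf m$ is essential, which is a contradiction.

Thus the essential $\sigma_{\mathbf m}$ have no common zero on $\mathcal X$. Hence, for each $j$ and all large $k$,
$$\T_{k\kappa}=\sum_{\mathbf m\text{ essential}}\T_{(k-j)\kappa}\,\sigma_{\mathbf m}^j+\T_{k\kappa}\mm_r .$$
This equality holds first for the associated graded spaces. It lifts because $\gr\T_{k\kappa}$ is finite over the nonnegatively graded algebra $\gr\T_0$, so its degrees are bounded below.

Now let $v\in V$ vanish in $B_{\mathbf m}\otimes_AV$ for all essential $\mathbf m$. By \eqref{sigma} there is $j$ with $\sigma_{\mathbf m}^j\otimes v=0$ for these $\mathbf m$. The last equality gives $\sigma_{\mathbf m}^k\otimes v=0$ for every $\mathbf m$. So $v$ vanishes in all the charts, and $v=0$ by (i). This proves (ii).

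In the situation of (iii), each $\gr Y_{m^a}(r_a)$ is the ring of functions on a smooth symplectic cone. It is graded by $\frac12\ZZ_{\ge0}$, and its bracket has degree $-1$. The bracket is nondegenerate on the cotangent space at the vertex, so that space lies in degree $\frac12$. The ring is therefore a polynomial ring on elements of degree $\frac12$. Their lifts have scalar commutators that form a nondegenerate matrix, so $Y_{m^a}(r_a)$ is a Weyl algebra. The slice has dimension $2|m^a|$, which gives the rank. \qed

In type $A$ every fundamental coweight is minuscule. When $\mu$ is dominant and all singularities have the colour of one end node, $Y_m(r)$ is a central quotient of a finite $W$-algebra of $\mathfrak{gl}(p)$, and all nilpotent orbits occur \cite{BK}, \cite{WWY}. Suppose that the differences $r_a-r_b$, $a\neq b$, which lie in $\frac12\ZZ$ are at least $N$ in absolute value. Then the singularities can be ordered as in Theorem \ref{weyl}. Hence the modules over this $W$-algebra quotient are glued from algebraic $D$-modules on finitely many affine spaces. By the argument of Corollary \ref{socle}, each of its simple modules is the socle of a simple module over a Weyl algebra.

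\begin{thebibliography}{KTWWY}\small

\bibitem[BB]{BB} A. Beilinson, J. Bernstein, Localisation de $\g$-modules, C. R. Acad. Sci. Paris 292 (1981).

\bibitem[BFN1]{BFN1} A. Braverman, M. Finkelberg, H. Nakajima, Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[BFN2]{BFN2} A. Braverman, M. Finkelberg, H. Nakajima, Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian, arXiv:1604.03625.

\bibitem[BFN3]{BFN3} A. Braverman, M. Finkelberg, H. Nakajima, Line bundles on Coulomb branches, arXiv:1805.11826.

\bibitem[BK]{BK} J. Brundan, A. Kleshchev, Shifted Yangians and finite $W$-algebras, Adv. Math. 200 (2006).

\bibitem[BPW]{BPW} T. Braden, N. Proudfoot, B. Webster, Quantizations of conical symplectic resolutions I, Ast\'erisque 384 (2016).

\bibitem[DK]{DK} C. Dodd, K. Kremnizer, A localization theorem for finite $W$-algebras, arXiv:0911.2210.

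\bibitem[FKPRW]{FKPRW} M. Finkelberg, J. Kamnitzer, K. Pham, L. Rybnikov, A. Weekes, Comultiplication for shifted Yangians and quantum open Toda lattice, Adv. Math. 327 (2018).

\bibitem[GKLO]{GKLO} A. Gerasimov, S. Kharchev, D. Lebedev, S. Oblezin, On a class of representations of the Yangian and moduli space of monopoles, Comm. Math. Phys. 260 (2005).

\bibitem[GKV]{GKV} V. Ginzburg, M. Kapranov, E. Vasserot, Residue construction of Hecke algebras, Adv. Math. 128 (1997).

\bibitem[GL]{GL} W. Geigle, H. Lenzing, Perpendicular categories with applications to representations and sheaves, J. Algebra 144 (1991).

\bibitem[GS]{GS} I. Gordon, J. T. Stafford, Rational Cherednik algebras and Hilbert schemes, Adv. Math. 198 (2005).

\bibitem[GTLW]{GTLW} S. Gautam, V. Toledano Laredo, C. Wendlandt, The meromorphic $R$-matrix of the Yangian, arXiv:1907.03525.

\bibitem[HS]{HS} T. Hodges, S. P. Smith, Sheaves of noncommutative algebras and the Beilinson--Bernstein equivalence of categories, Proc. Amer. Math. Soc. 93 (1985).

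\bibitem[HZ]{HZ} D. Hernandez, H. Zhang, Shifted Yangians and polynomial $R$-matrices, arXiv:2103.10993.

\bibitem[JS]{JS} A. Joseph, J. T. Stafford, Modules of $\mathfrak k$-finite vectors over semi-simple Lie algebras, Proc. London Math. Soc. 49 (1984).

\bibitem[Ka]{Ka} M. Kashiwara, On level-zero representations of quantized affine algebras, Duke Math. J. 112 (2002).

\bibitem[Kl]{Kl} D. Klyuev, Residue construction of quantized Coulomb branches, arXiv:2608.01379.

\bibitem[KLLPW]{KLLPW} J. Kamnitzer, A. Labelle, A. Leroux-Lapierre, T. Pinet, A. Weekes, Category $\mathcal O$ for truncated shifted Yangians and the bi-infinite Bott--Samelson variety, arXiv:2607.04480.

\bibitem[KP]{KP} V. Krylov, I. Perunov, Almost dominant generalized slices and convolution diagrams over them, Adv. Math. 392 (2021).

\bibitem[KPW]{KPW} J. Kamnitzer, K. Pham, A. Weekes, Hamiltonian reduction for affine Grassmannian slices and truncated shifted Yangians, arXiv:2009.11791.

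\bibitem[KR]{KR} M. Kashiwara, R. Rouquier, Microlocalization of rational Cherednik algebras, Duke Math. J. 144 (2008).

\bibitem[Kr]{Kr} V. Krylov, Integrable crystals and restriction to Levi via generalized slices in the affine Grassmannian, arXiv:1709.00391.

\bibitem[KTWWY]{KTWWY} J. Kamnitzer, P. Tingley, B. Webster, A. Weekes, O. Yacobi, On category $\mathcal O$ for affine Grassmannian slices and categorified tensor products, Proc. London Math. Soc. 119 (2019).

\bibitem[KWWY]{KWWY} J. Kamnitzer, B. Webster, A. Weekes, O. Yacobi, Yangians and quantizations of slices in the affine Grassmannian, Algebra Number Theory 8 (2014).

\bibitem[MW]{MW} D. Muthiah, A. Weekes, Symplectic leaves for generalized affine Grassmannian slices, arXiv:1902.09771.

\bibitem[NW]{NW} H. Nakajima, A. Weekes, Coulomb branches of quiver gauge theories with symmetrizers, arXiv:1907.06552.

\bibitem[We]{We} A. Weekes, Generators for Coulomb branches of quiver gauge theories, arXiv:1903.07734.

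\bibitem[Web]{Web} B. Webster, Koszul duality between Higgs and Coulomb categories $\mathcal O$, arXiv:1611.06541.

\bibitem[WWY]{WWY} B. Webster, A. Weekes, O. Yacobi, A quantum Mirkovi\'c--Vybornov isomorphism, Represent. Theory 24 (2020).

\end{thebibliography}
\end{document}
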